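\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{cor*}{Corollary}

\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\sig}{\sigma}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Mean values on nilpotent groups]{The main conjecture in Vinogradov's mean value theorem on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp form of Vinogradov's mean value theorem, and the corresponding restriction and decoupling inequalities, for every translation-dilation invariant curve in a nilpotent group of any step. The argument is short and does not use the commutative theorem. We apply the result to discrete fractional integral operators.
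\end{abstract}
\maketitle

\section{Introduction}
On a discrete group $\Ga$, a Radon transform along a curve $A:\Z\to\Ga$ is an operator
\[ Rf(x)=\sum_m f(xA(m)^{-1})K(m). \]
Many estimates for $R$ begin by composing it repeatedly with its adjoint, and this leads to the equation
\beq\label{system}
A(m_1)A(m_2)^{-1}\cdots A(m_{2s-1})A(m_{2s})^{-1}=e,\qquad 1\le m_i\le N.
\eeq
Let $J_s(N)$ be the number of its integer solutions. For the moment curve in $\Z^k$ this is Vinogradov's mean value, for which the main conjecture was proved in \cite{Woo16} ($k=3$) and \cite{BDG} ($k\ge4$); see also \cite{Woo19}.

\begin{theorem}[Wooley; Bourgain, Demeter and Guth]\label{classical}
If $A(m)=(m,m^2,\dots,m^k)$, then $J_s(N)\ll N^\ep(N^s+N^{2s-k(k+1)/2})$ for all $s\ge1$ and $\ep>0$.
\end{theorem}

When $\Ga$ is nilpotent but not abelian, the order of the factors in (\ref{system}) matters, and $J_s(N)$ is no longer a moment of a Weyl sum. Pierce \cite{Pie} bounded a fractional integral on the first discrete Heisenberg group by counting alternating products of length three, and described the difficulty of counting longer ones. In this paper we determine the size of $J_s(N)$, for all $s$, for every curve in a nilpotent group that has the symmetries of the moment curve.

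Let $\g$ be a nilpotent Lie algebra over $\Q$ of dimension $d\ge1$, and let $G$ be $\g$ with the Baker--Campbell--Hausdorff product. Consider a polynomial curve
\[ A(t)=tX_1+t^2X_2+\cdots \]
in $G$ whose coefficients generate $\g$. We call $A$ \emph{translation-dilation invariant} if for all rational $u\neq0$ and $v$ there is an automorphism $\phi_{u,v}$ of $\g$, and hence of $G$, such that
\beq\label{TD}
A(ut+v)=A(v)\,\phi_{u,v}(A(t)).
\eeq
In that case $\phi_{u,0}X_j=u^jX_j$. Thus there is a grading $\g=\g_1\oplus\cdots\oplus\g_L$, where $\g_l$ is spanned by the iterated brackets of the $X_j$ whose indices add up to $l$. We put
\[ D=\sum_{l=1}^L l\dim\g_l, \]
and we let $\Ga$ be the group generated by $A(\Z)$. For the moment curve, $D=k(k+1)/2$. Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be translation-dilation invariant. For all $s\ge1$ and $\ep>0$,
\[ N^s+N^{2s-D}\ll J_s(N)\ll N^\ep(N^s+N^{2s-D}). \]
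\end{theorem}

Implied constants may depend on $A$, on $\ep$, and on fixed exponents such as $s$. Here are three families of curves to which the theorem applies.

(a) Give the Heisenberg group $\HH^k$ the law $(z,y)(z',y')=(z+z',y+y'+\om(z,z'))$, where $\om(z,z')=2(z_2\cdot z_1'-z_1\cdot z_2')$. Let $A(t)=(\ga(t),0)$, where $\ga=(\ga_1,\ga_2)$ and
\[ \ga_1(t)=(t^j)_{1\le j\le k},\qquad \ga_2(t)=\Big((-1)^{j-1}\tbinom{2k+1}{j}t^{2k+1-j}\Big)_{1\le j\le k}. \]
Then $\om(\ga'(t),\ga'(t'))=4k(2k+1)(t-t')^{2k-1}$. So the linear map taking $\ga(t)$ to $\ga(ut+v)-\ga(v)$ multiplies $\om$ by $u^{2k+1}$. Also $\om(\ga(v),\ga(ut+v))$ is a linear function of $\ga(t)$. These two facts give (\ref{TD}), with $D=(k+1)(2k+1)$. For instance, the system
\[ \sum_i(-1)^im_i=\sum_i(-1)^im_i^2=\sum_{i<j}(-1)^{i+j}m_im_j(m_i-m_j)=0 \]
in twelve variables has $O(N^{6+\ep})$ solutions.

(b) In the free nilpotent group of any step on two generators $x,y$, let $A(t)=y^tx^{-t}$. Translations act through conjugation by $x^v$. Here $\Ga$ is the normal closure of $yx^{-1}$, and $D+1$ is the degree of growth of the free nilpotent group.

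(c) Let $\g$ be free nilpotent of step $r$ on $Y_1,\dots,Y_k$, and define $A$ by $A(0)=e$ and $A^{-1}A'=\sum_j t^{j-1}Y_j$. An affine change of $t$ amounts to a linear change of the generators, so (\ref{TD}) holds. Every polynomial curve through the identity in a nilpotent Lie group is a homomorphic image of one of these. In Section \ref{sec_app} we deduce a version of Hua's lemma for all such curves.

Theorem \ref{main} is a case of a restriction estimate. Let $\Mcal$ be the von Neumann algebra of bounded left convolution operators on $\ell^2(\Ga)$. We identify an operator with its kernel and write $F=\sum_x F(x)x$. The trace is $\tau(F)=F(e)$. We set $|F|=(F^*F)^{1/2}$ and $\|F\|_q=\tau(|F|^q)^{1/q}$, and $\|F\|_\infty$ is the operator norm. If $\Ga=\Z^k$, these are the $L^q$ norms of a Fourier series. In general,
\beq\label{moment}
J_s(N)=\|S_N\|_{2s}^{2s},\qquad S_N=\sum_{m=1}^N A(m)\in\Mcal .
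\eeq

\begin{theorem}\label{restriction}
Let $A$ be translation-dilation invariant. For $2\le q\le\infty$, $\ep>0$ and complex numbers $a_m$,
\[ \Big\|\sum_{m=1}^N a_mA(m)\Big\|_q\ll N^\ep\big(1+N^{1/2-D/q}\big)\Big(\sum_{m=1}^N|a_m|^2\Big)^{1/2}. \]
\end{theorem}

This follows in turn from a decoupling inequality, Theorem \ref{decoupling} below. As an application we consider the fractional Radon transform
\[ T^\lam f(x)=\sum_{m\ge1}\frac{f(xA(m)^{-1})}{m^\lam}. \]

\begin{theorem}\label{fractional}
Let $A$ be translation-dilation invariant and let $1/2<\lam<1$. Then $T^\lam$ is bounded from $\ell^p(\Ga)$ to $\ell^q(\Ga)$ whenever
\begin{itemize}
\item[(i)] $1/q<1/p-(1-\lam)/D$,
\item[(ii)] $1/q<\lam$ and $1/p>1-\lam$.
\end{itemize}
\end{theorem}

Condition (ii) is necessary, and so is (i) with equality allowed. We do not treat the case of equality, the range $\lam\le1/2$, or the removal of $N^\ep$.

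The link between discrete fractional integrals and mean values of Weyl sums is due to Stein and Wainger \cite{SW} and was developed in \cite{PieW}. In \cite{HKLMY} and \cite{DHV}, Theorem \ref{classical} is converted into $\ell^p\to\ell^q$ bounds by the Hausdorff--Young inequality, and our deduction of Theorem \ref{fractional} follows them. For $k$-th powers in $\Z$, see also the recent work \cite{HY}, whose Diophantine input is derived from the weak Bombieri--Lang conjecture. On groups of step two, long alternating products were used by Ionescu, Magyar and Wainger \cite{IMW} to bound singular Radon transforms. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} obtained an asymptotic formula for a system of the type (\ref{system}) in step two, when the number of variables is sufficiently large. Extensions of their pointwise ergodic theorem to every step have just appeared in \cite{PET} and been announced in \cite{NPR}. We know of no earlier bound that is sharp at $s=D$ in a nonabelian group.

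Our method is as follows. The best constant in the decoupling inequality grows with an exponent $\Psi(q)$ that is convex in $q$. At a point where $\Psi$ is differentiable, its derivative fixes the size of a nearly extremal operator at every intermediate scale. A single $L^2$ estimate for a product of $d$ operators then gives $\Psi(q)\le(q-2D)\Psi'(q)$, so $\Psi$ vanishes up to $2D$. The factors are never reordered, and there is no induction on the degree or the step. In particular we obtain another proof of Theorem \ref{classical}.

Several ingredients have well-known ancestors. Congruences to unequal moduli come from Linnik's lemma \cite{Lin} and from efficient congruencing \cite{Woo16}. Our normalization of the decoupling constant and the truncation by amplitude are modelled on \cite{GMW} and its non-archimedean version \cite{GLY}. The selection of transverse pieces is a variant of the argument of \cite{BG}. The growth of dimension along iterated products is as in \cite{Chr} and \cite{CNSW}. Lemma \ref{ballbox} is a ball-box estimate in the spirit of \cite{NSW}, with weights related to the degree of a submanifold \cite{MV}.

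In Section \ref{sec_red} we reduce the upper bounds to the vanishing of $\Psi$. In Section \ref{sec_iter} we prove this vanishing, assuming the $L^2$ estimate, which is established in Section \ref{sec_bound}. Section \ref{sec_app} contains the applications, and Section \ref{sec_nec} gives the examples that show sharpness.

\section{Reduction to a growth exponent}\label{sec_red}
We use the following standard facts about $\Mcal$, in which all exponents lie in $(0,\infty]$; see \cite{FK}. We have $\|F^*\|_r=\|F\|_r$ and $\|FF^*\|_{r/2}=\|F\|_r^2$. H\"older's inequality $\|FF'\|_r\le\|F\|_p\|F'\|_q$ holds when $1/r=1/p+1/q$. The function $\|\cdot\|_r^{\min(r,1)}$ is subadditive. If $\mu_F(y)=\tau(\one_{(y,\infty)}(|F|))$, then $\mu_{F+F'}(y+y')\le\mu_F(y)+\mu_{F'}(y')$. Finally, $\|F\|_2^2=\sum_x|F(x)|^2$.

The support of an operator means the support of its kernel. The operators supported in a subgroup $\Lambda$ form a copy of the von Neumann algebra of $\Lambda$, with the same trace. If $F$ is supported in a coset $x\Lambda$, then $F^*F$ lies in this subalgebra. Hence every truncation $F\one_I(|F|)$ is again supported in $x\Lambda$.

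By a \emph{class} we mean a residue class in $\Z$ modulo a power of $2$, and $\Pcal_n$ is the set of classes modulo $2^n$. For a class $\theta$, let $C_\theta$ be the set of all products
\[ A(u_1)A(u_2)^{-1}A(u_3)\cdots A(u_{2r+1}),\qquad r\ge0,\quad u_i\in\theta. \]
Since $A(0)=e$, we have $C_\Z=\Ga$. By (\ref{TD}), the map
\beq\label{affine}
x\mapsto A(v)\,\phi_{2^b,v}(x)\qquad(v\in\Z,\ b\ge0)
\eeq
takes $C_\theta$ onto $C_{v+2^b\theta}$. In particular each $C_\theta$ is a coset of a subgroup of $\Ga$. Note that $X_1\ne0$, since otherwise (\ref{TD}) would give $A'(v)=0$ for all $v$. The $X_1$-coordinate is a homomorphism $G\to\Q$ that maps $C_\theta$ into $\theta$, so the sets $C_\theta$ with $\theta\in\Pcal_n$ are disjoint.

Let $\Acal_n$ be the space of sums $F=\sum_{\theta\in\Pcal_n}F_\theta$ in which $F_\theta\in\Mcal$ is supported in $C_\theta$. For $\sig\in\Pcal_b$ with $b\le n$, we write $F_\sig=\sum_{\theta\subset\sig}F_\theta$. This operator is supported in $C_\sig$.

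\begin{theorem}\label{decoupling}
For $2\le q\le2D$, $\ep>0$ and $F\in\Acal_n$,
\[ \|F\|_q\ll2^{\ep n}\Big(\sum_{\theta\in\Pcal_n}\|F_\theta\|_q^2\Big)^{1/2}. \]
\end{theorem}

If $N\le2^n<2N$, each class in $\Pcal_n$ contains at most one $m\in[1,N]$. So Theorem \ref{decoupling} gives Theorem \ref{restriction} for $q\le2D$. Larger $q$ follow from the bound $\|\sum a_mA(m)\|_\infty\le N^{1/2}(\sum|a_m|^2)^{1/2}$. The upper bound in Theorem \ref{main} then follows from (\ref{moment}).

It is easier to work with a different normalization. For $F\in\Acal_n$ put
\[ w_n(F)=\Big(\sum_{\theta\in\Pcal_n}\|F_\theta\|_\infty^2\Big)^{1/2}. \]
For $q\ge2$, let $K_q(n)$ be the least constant such that
\beq\label{Kdef}
\|F\|_q^q\le K_q(n)\,w_n(F)^{q-2}\|F\|_2^2\qquad(F\in\Acal_n).
\eeq
Since $\|F\|_\infty\le2^{n/2}w_n(F)$, we have $1\le K_q(n)\le2^{n(q-2)/2}$. The map (\ref{affine}) is an isomorphism onto a subgroup followed by a translation, so it preserves all the norms. Therefore
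\beq\label{rescale}
\|F_\sig\|_q^q\le K_q(n-b)\,w_n(F_\sig)^{q-2}\|F_\sig\|_2^2\qquad(\sig\in\Pcal_b,\ b\le n).
\eeq
Define
\[ \Psi(q)=\limsup_{n\to\infty}\frac{\log_2K_q(n)}{n}. \]
For each $F\neq0$ the function $\log\tau(|F|^q)$ is convex in $q$, and convexity survives suprema and upper limits. Thus $\Psi$ is convex on $[2,\infty)$. It is nonnegative and $\Psi(2)=0$, so it is nondecreasing. Our goal is
\beq\label{goal}
\Psi(2D)=0.
\eeq

Let us check that (\ref{goal}) implies Theorem \ref{decoupling}. The case $q=2$ is orthogonality. Let $2<q\le2D$ and $n\geq1$, and normalize so that $\sum_\theta\|F_\theta\|_q^2=1$. For $T\in2^\Z$ put
\[ F^T=\sum_{F_\theta\ne0}F_\theta\,\one_{(T/2,T]}\big(|F_\theta|/\|F_\theta\|_q\big). \]
These operators belong to $\Acal_n$ and are orthogonal in $L^2$. They satisfy $w_n(F^T)\le T$ and $\sum_TT^{q-2}\|F^T\|_2^2\le2^{q-2}$. Given $y\in2^\Z$, the sum of the $F^T$ with $T\le2^{-n}y$ has operator norm at most $y$. We estimate the next $n$ terms in $L^q$ by (\ref{Kdef}), and the remaining terms in $L^2$. This gives
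\[ \mu_F(3y)\le \frac{n^qK_q(n)}{y^q}\sum_{2^{-n}y<T\le y}T^{q-2}\|F^T\|_2^2+\frac1{y^2}\sum_{T>y}\|F^T\|_2^2. \]
Multiplying by $y^q$ and summing over $y\in2^\Z$, we find $\|F\|_q^q\ll n^{q+1}K_q(n)$. By (\ref{goal}) this is $O(2^{\ep n})$, as required.

\section{Iteration}\label{sec_iter}
Write $\Pi(F_0,\dots,F_j)=F_0F_1^*F_2F_3^*\cdots$ for the alternating product of $j+1$ operators. From now until the end of Section \ref{sec_bound}, absolute values of parameters, and of polynomials in them, are $2$-adic. We shall prove the next proposition in Section \ref{sec_bound}.

\begin{prop}\label{L2}
There are integers $l_0,\dots,l_{d-1}\in[1,L]$ with
\[ l_0=1,\qquad l_0+\dots+l_{d-1}=D, \]
and a nonzero polynomial $\Delta\in\Q[t_0,\dots,t_{d-1}]$ depending only on the differences of its variables, for which the following holds. Call a tuple of classes $(\sig_0,\dots,\sig_{d-1})$ \emph{transverse} if $|\Delta|$ is bounded away from zero on $\sig_0\times\dots\times\sig_{d-1}$. For each transverse tuple, all sufficiently large integers $a$, and all $F^{(j)}\in\Acal_{l_ja}$,
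\[ \big\|\Pi\big(F^{(0)}_{\sig_0},\dots,F^{(d-1)}_{\sig_{d-1}}\big)\big\|_2\ll\|F^{(0)}\|_2\prod_{j=1}^{d-1}w_{l_ja}(F^{(j)}). \]
The implied constant depends only on $A$ and the tuple.
\end{prop}

We first show that a nearly extremal $F$ has a large transverse product. In the commutative case one selects the classes pointwise, which cannot be done for operators. We instead lengthen the product by one factor at a time, splitting the last class in two.

\begin{lemma}\label{branch}
Let $q>2$ and $0<\psi<\Psi(q)$. There are a transverse tuple and a constant $c_0>0$ such that, for infinitely many $n$, some $F\in\Acal_n$ with $w_n(F)=1$ satisfies
\[ \tau\big(|\Pi(F_{\sig_0},\dots,F_{\sig_{d-1}})|^{q/d}\big)\ge c_02^{\psi n}\|F\|_2^2. \]
\end{lemma}

\begin{proof}
The sequence $2^{-\psi n}K_q(n)$ is unbounded. So there are infinitely many $n$ such that
\[ K_q(n-c)\le2^{-\psi c}K_q(n)\qquad(0\le c\le n). \]
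For each of these choose $F\in\Acal_n$ with $w_n(F)=1$ such that $M=\|F\|_q$ satisfies
\beq\label{M}
M^q\ge\tfrac12K_q(n)\|F\|_2^2\ge\tfrac122^{\psi n}\|F\|_2^2.
\eeq
By (\ref{rescale}) and H\"older's inequality for sums,
\beq\label{small}
\sum_{\sig\in\Pcal_c}\|F_\sig\|_q^2\le\big(K_q(n-c)\|F\|_2^2\big)^{2/q}\le2\cdot2^{-2\psi c/q}M^2\qquad(0\le c\le n).
\eeq

Starting from $\Delta_{d-1}=\Delta$, define nonzero polynomials $\Delta_j(t_0,\dots,t_j)$ by
\beq\label{Delta}
\Delta_{j+1}=(t_{j+1}-t_j)^{e_j}\big(\Delta_j+(t_{j+1}-t_j)R_j\big),
\eeq
where $e_j\ge0$ and $R_j$ is a polynomial. Each $\Delta_j$ depends only on differences, so $\Delta_0$ is a nonzero constant. We claim that for each $j\le d-1$, along a subsequence of our integers $n$, there are fixed classes $\sig_0,\dots,\sig_j$ such that $|\Delta_j|\gg1$ on their product and
\beq\label{induct}
\|\Pi(F_{\sig_0},\dots,F_{\sig_j})\|_{q/(j+1)}\gg M^{j+1}.
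\eeq
All constants here are independent of $n$. For $j=0$ take $\sig_0=\Z$.

Assume the claim for some $j<d-1$. We suppose that $j$ is even; for odd $j$, interchange each $F_\sig$ below with its adjoint. Put $Y=\Pi(F_{\sig_0},\dots,F_{\sig_{j-1}})$. Then $\|Y\|_{q/j}\ll M^j$ by (\ref{small}). (If $j=0$, then $Y=1$ and $q/j=\infty$.) Split $\sig_j$ into finitely many classes $\sig$, so small that
\[ |(t_{j+1}-t_j)R_j|<|\Delta_j|\quad\text{on }\sig_0\times\dots\times\sig_{j-1}\times\sig\times\sig. \]
By (\ref{induct}), one of them has $\|YF_\sig\|_{q/(j+1)}\gg M^{j+1}$. Now
\[ \|YF_\sig\|_{q/(j+1)}^2=\|YF_\sig F_\sig^*Y^*\|_{q/(2j+2)}\le\|YF_\sig F_\sig^*\|_{q/(j+2)}\|Y\|_{q/j}, \]
and hence $\|YF_\sig F_\sig^*\|_{q/(j+2)}\gg M^{j+2}$.

Expand $F_\sig F_\sig^*=\sum F_{\sig'}F_{\sig''}^*$, where $\sig',\sig''$ run over the classes modulo $2^c$ inside $\sig$. By (\ref{small}), the diagonal terms satisfy
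\[ \Big\|Y\sum_{\sig'}F_{\sig'}F_{\sig'}^*\Big\|_{q/(j+2)}\le\|Y\|_{q/j}\sum_{\sig'}\|F_{\sig'}\|_q^2\ll2^{-2\psi c/q}M^{j+2}. \]
Thus if $c$ is a large enough constant, there are $\sig'\ne\sig''$ with
\[ \|YF_{\sig'}F_{\sig''}^*\|_{q/(j+2)}\gg M^{j+2}. \]
Along a subsequence this pair is fixed. Replace $\sig_j$ by $\sig'$ and put $\sig_{j+1}=\sig''$. On the new product of classes $|t_{j+1}-t_j|>2^{-c}$, so (\ref{Delta}) gives $|\Delta_{j+1}|\gg1$. This proves the claim. The lemma follows from the case $j=d-1$ and (\ref{M}).
\end{proof}

We can now prove (\ref{goal}). Suppose that $\Psi(2D)>0$. As $\Psi$ is convex, there is a $q\in(2,2D)$ at which $\Psi(q)>0$ and the derivative $\kappa=\Psi'(q)\ge0$ exists.

Apply Lemma \ref{branch} for a sequence of values of $\psi$ increasing to $\Psi(q)$. For each value choose one very large $n$, and put
\[ a=\lfloor n/L\rfloor,\qquad b_j=l_ja,\qquad \nu=\|F\|_2^2. \]
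We take $n$ so large that Proposition \ref{L2} applies, and that its constant and $1/c_0$ are both at most $2^{o(n)}$. All limits below are along this sequence of $n$. Note that $b_j\le n$ and $b_j/n\to\beta_j=l_j/L$.

We next split $F$ according to the size of its pieces modulo $2^b$. Put $I_1=[0,1]$, and $I_T=(T/2,T]$ for $T=2,4,\dots,2^n$. For $b\le n$ define
\[ F^{b,T}=\sum_{\theta\in\Pcal_b,\ F_\theta\ne0}F_\theta\,\one_{I_T}\big(|F_\theta|/w_n(F_\theta)\big). \]
Then $F^{b,T}\in\Acal_b$ and $F=\sum_TF^{b,T}$. For every $r\ge2$ we have
\beq\label{pieces}
w_b(F^{b,T})\le T,\qquad\|F^{b,T}\|_2^2\le(T/2)^{2-r}K_r(n-b)\,\nu.
\eeq
The first bound holds because $\sum_\theta w_n(F_\theta)^2=1$. The second is trivial for $T=1$. For $T\ge2$, the class $\theta$ contributes at most $(Tw_n(F_\theta)/2)^{2-r}\|F_\theta\|_r^r$, and we apply (\ref{rescale}) and sum over $\theta$.

In the product of Lemma \ref{branch}, split the factor $F_{\sig_j}$ in this way with $b=b_j$. There are $(n+1)^d$ terms. So we can choose $T_0,\dots,T_{d-1}$ such that
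\[ W=\Pi\big(F^{b_0,T_0}_{\sig_0},\dots,F^{b_{d-1},T_{d-1}}_{\sig_{d-1}}\big) \]
satisfies $\tau(|W|^{q/d})\ge2^{\Psi(q)n-o(n)}\nu$. Passing to a subsequence, we may assume that $n^{-1}\log_2T_j$ tends to a limit $y_j$. Define
\[ \Theta(p)=\limsup\frac1n\log_2\frac{\tau(|W|^{p/d})}{\nu}\qquad(p\ge2). \]
This is a convex function, and $\Theta(q)\ge\Psi(q)$.

By H\"older's inequality, (\ref{Kdef}) and (\ref{pieces}), for any $p,r_0,\dots,r_{d-1}\ge2$,
\[ \tau(|W|^{p/d})\le\prod_j\|F^{b_j,T_j}_{\sig_j}\|_p^{p/d}\ll\nu\prod_j\Big(T_j^{p-r_j}K_p(b_j)K_{r_j}(n-b_j)\Big)^{1/d}. \]
Therefore
\beq\label{master}
\Theta(p)\le\frac1d\sum_{j=0}^{d-1}\Big((p-r_j)y_j+\beta_j\Psi(p)+(1-\beta_j)\Psi(r_j)\Big).
\eeq

We use (\ref{master}) twice. First take $p=q$, $r_j=r$ for one index $j$, and $r_i=q$ for the others. Since $\Theta(q)\ge\Psi(q)$, we get
\[ (q-r)y_j+(1-\beta_j)(\Psi(r)-\Psi(q))\ge0\qquad(r\ge2). \]
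The left side vanishes at $r=q$, so its derivative vanishes there. That is,
\beq\label{y}
y_j=(1-\beta_j)\kappa.
\eeq
Next take every $r_j$ equal to $p$. This gives $\Theta\le\Psi$ on $[2,\infty)$, with equality at the interior point $q$. In particular the convex function $\Theta$ never takes the value $-\infty$. A supporting line of $\Theta$ at $q$ also supports $\Psi$, so it has slope $\kappa$. Hence
\beq\label{lower}
\Theta(2d)\ge\Psi(q)-q\kappa+2d\kappa.
\eeq

On the other hand, $\Theta(2d)$ measures $\|W\|_2^2$. By Proposition \ref{L2} and (\ref{pieces}) with $r=q$,
\[ \|W\|_2^2\le2^{o(n)}\,T_0^{2-q}K_q(n-a)\,\nu\prod_{j\ge1}T_j^2. \]
We insert (\ref{y}), and recall that $\beta_0=1/L$ and $\sum_j\beta_j=D/L$. The result is
\beq\label{upper}
\Theta(2d)\le\Big(1-\frac1L\Big)(\Psi(q)-q\kappa)+2\kappa\Big(d-\frac DL\Big).
\eeq
Comparing (\ref{lower}) and (\ref{upper}) gives
\[ \Psi(q)\le(q-2D)\kappa\le0, \]
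a contradiction. This proves (\ref{goal}), subject to Proposition \ref{L2}.

\section{Bounding the transverse product}\label{sec_bound}
The proof of Proposition \ref{L2} rests on one fact: a transverse product of $j+1$ factors determines its last parameter modulo $2^{l_ja}$, up to $O(1)$ choices. We first define the weights $l_j$.

Put $A_j(t)=A(t)^{(-1)^j}$ and
\[ g_j(t_0,\dots,t_j)=A_0(t_0)A_1(t_1)\cdots A_j(t_j). \]
By (\ref{TD}), adding $v$ to every $t_i$ transforms $x=g_j(t)$ by the map
\beq\label{shift}
x\mapsto A(v)\phi_{1,v}(x)\quad(j\text{ even}),\qquad x\mapsto A(v)\phi_{1,v}(x)A(v)^{-1}\quad(j\text{ odd}).
\eeq
Let $\xi_i=(\partial_ig_j)g_j^{-1}\in\g$ be the right logarithmic derivative with respect to $t_i$, evaluated at $t_0=0$. It is the same for all $j\ge i$, and it is a polynomial in $t_1,\dots,t_i$. Also $\xi_0=X_1$.

\begin{lemma}\label{rank}
The vectors $\xi_0,\dots,\xi_{d-1}$ are linearly independent over $\Q(t_1,\dots,t_{d-1})$.
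\end{lemma}

\begin{proof}
Work over $\mathbb C$. Let $Z_j$ be the Zariski closure of the image of $g_j$, and let $Z_{-1}=\{e\}$. Each $Z_j$ is irreducible and contains $Z_{j-1}A_j(t)$ for all $t$. If $\dim Z_j=\dim Z_{j-1}$, then $Z_{j-1}A_j(t)=Z_j$ for every $t$, including $t=0$. The right stabilizer of $Z_{j-1}$ is then an algebraic subgroup containing the curve. Such a subgroup is a Lie subalgebra containing every $X_i$, so it is the whole group, and $\dim Z_{j-1}=d$.

It follows that $\dim Z_j=j+1$ for $j\le d-1$. So the Jacobian of $g_{d-1}$ is nonzero at some rational point. By (\ref{shift}), it is nonzero at a point with $t_0=0$.
\end{proof}

Put $V_l=\g_1\oplus\dots\oplus\g_l$, with $V_0=0$ and $V_l=\g$ for $l\ge L$. Working over $\Q(t_1,\dots,t_{d-1})$, let $l_j$ be the least $l$ for which
\[ \xi_j\in V_l+\operatorname{span}(\xi_0,\dots,\xi_{j-1}). \]
Then $1\le l_j\le L$ and $l_0=1$. We have $l_j>l$ exactly when $\xi_j$ is independent of its predecessors modulo $V_l$. By Lemma \ref{rank}, this happens for $d-\dim V_l$ indices $j$. Hence
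\[ \sum_{j=0}^{d-1}l_j=\sum_{l\ge0}(d-\dim V_l)=D. \]

Since $\xi_0\in V_1$, for each $j\ge1$ there are $c_{ij}\in\Q(t_1,\dots,t_j)$ such that
\[ \zeta_j=\xi_j+\sum_{1\le i<j}c_{ij}\xi_i\in V_{l_j}. \]
Put $\zeta_0=X_1$. Let $\Delta^0(t_1,\dots,t_{d-1})$ be the product of $\det(\xi_0,\dots,\xi_{d-1})$ and the denominators of all the $c_{ij}$. We define
\[ \Delta(t_0,\dots,t_{d-1})=\Delta^0(t_1-t_0,\dots,t_{d-1}-t_0). \]
At any point where $\Delta^0\ne0$, the $\zeta_j$ form a basis of $\g$. Counting dimensions shows that those with $l_j\le l$ form a basis of $V_l$. We also set
\[ h_j(t_1,\dots,t_j)=g_j(0,t_1,\dots,t_j),\qquad E_j=\partial_j+\sum_{1\le i<j}c_{ij}\partial_i. \]
For $1\le i\le j$ these vector fields satisfy
\beq\label{frame}
(E_ih_j)h_j^{-1}=\zeta_i,\qquad E_it_j=\delta_{ij}.
\eeq

Now extend scalars to $\Q_2$. Take a basis of $\g$ that respects the grading, and multiply it by a large power of $2$, so that the group law has coefficients in $\Z_2$. Let $|x|$ be the maximum norm in this basis. Writing $x_l$ for the component of $x$ in $\g_l$, put
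\[ \rho(x)=\max_l|x_l|^{1/l}. \]
The component $(xy)_l$ is weighted homogeneous of degree $l$ and has integral coefficients. Thus $\rho(xy)\le\max(\rho(x),\rho(y))$, and $\{\rho\le\eta\}$ is a group for every $\eta>0$. Likewise $\{|x|\le\eta\}$ is a group for $\eta\le1$.

Fix $t^*\in\Z_2^d$ with $\Delta(t^*)\ne0$, and let $c$ be a large integer. Put
\[ U_j=t_j^*-t_0^*+2^c\Z_2,\qquad U^j=U_1\times\dots\times U_j. \]
In the rest of this section, constants may depend on $t^*$ and $c$.

\begin{lemma}\label{ballbox}
If $c$ is large enough, the following hold for $1\le j\le d-1$.
\begin{itemize}
\item[(a)] Given $t\in U^j$, $1\le i\le j$ and a sufficiently small $z\in\Z_2$, there is $t'\in U^j$ with
\[ t'=t+zE_i(t)+O(|z|^2),\quad t_j'=t_j+\delta_{ij}z,\quad\rho\big(h_j(t')h_j(t)^{-1}\big)\ll|z|^{1/l_i}. \]
\item[(b)] For all $t,t'\in U^j$, we have $|t_j'-t_j|\ll\rho\big(h_j(t')h_j(t)^{-1}\big)^{l_j}$.
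\end{itemize}
\end{lemma}

\begin{proof}
Take $c$ so large that $\Delta^0$ has no zero on $U^{d-1}$.

(a) Let $t(z)$ be the formal integral curve of $E_i$ starting at $t$, and let $t'$ be its Taylor polynomial of degree $L$. The coefficients are rational functions of $t$ without poles on $U^j$, so they are bounded. Hence $t'\in U^j$ for small $z$, and the first two assertions follow, the second by (\ref{frame}).

The formal series $x(z)=h_j(t(z))h_j(t)^{-1}$ has no constant term. By (\ref{frame}) it satisfies
\[ \frac{dx}{dz}=\frac{\operatorname{ad}x}{\exp(\operatorname{ad}x)-1}\,\zeta_i(t(z)). \]
All coefficients of $\zeta_i(t(z))$ lie in $V_{l_i}$. By induction on $m$, the coefficient of $z^m$ in $x(z)$ lies in $V_{ml_i}$. So $x_l(z)$ vanishes to order at least $l/l_i$. The same is true of the components of $h_j(t')h_j(t)^{-1}$, which agrees with $x(z)$ modulo $z^{L+1}$. This last expression is a polynomial in $z$ with bounded coefficients, and the third assertion follows.

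(b) Let $\eta=\rho(h_j(t')h_j(t)^{-1})$; we may assume that $\eta$ is small. Write $t'-t=\sum_iz_iE_i(t)$. By Taylor's formula,
\[ h_j(t')h_j(t)^{-1}=\sum_{i=1}^jz_i\zeta_i(t)+O(|t'-t|^2). \]
In the basis $\zeta_0,\dots,\zeta_{d-1}$, the $i$-th coordinate is a bounded linear form that vanishes on $V_{l_i-1}$. Applying it gives
\beq\label{z}
|z_i|\ll\eta^{l_i}+|t'-t|^2.
\eeq
The constant does not grow when $c$ increases. So for large $c$ we obtain $|t'-t|\ll\eta$.

We now move $t$ closer to $t'$ without changing $t_j$. Suppose that
\beq\label{newton}
|t'-t|\ll\eta^m,\qquad\rho\big(h_j(t')h_j(t)^{-1}\big)\ll\eta
\eeq
for some $m$ with $1\le m<l_j$. Then (\ref{z}) still applies. If $l_i>m$, it gives $|z_i|\ll\eta^{m+1}$. If $l_i\le m$, then $i\ne j$ and $|z_i|\ll\eta^m\le\eta^{l_i}$. For each $i$ of the second kind in turn, move $t$ by part (a) with $z=z_i$. Each move fixes $t_j$, and multiplies $h_j(t)$ on the left by an element with $\rho\ll\eta$. The final point is
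\[ t+\sum_{l_i\le m}z_iE_i(t)+O(\eta^{2m})=t'+O(\eta^{m+1}), \]
so it satisfies (\ref{newton}) with $m+1$ in place of $m$. After $l_j-1$ rounds we conclude that $|t_j'-t_j|\ll\eta^{l_j}$.
\end{proof}

Our operators are supported on the cosets $C_\theta$, which are much larger than arcs of the curve. The next lemma shows that this causes no loss. Write
\[ C(\theta_0,\dots,\theta_j)=C_{\theta_0}C_{\theta_1}^{-1}C_{\theta_2}\cdots C_{\theta_j}^{(-1)^j}. \]

\begin{lemma}\label{overlap}
Let $c$ be large, let $\sig_i\in\Pcal_c$ be the class congruent to $t_i^*$, and let $a$ be sufficiently large. Let $1\le j\le d-1$, and for $i\le j$ let $\theta_i,\theta_i'\in\Pcal_{l_ia}$ be contained in $\sig_i$. If $C(\theta_0,\dots,\theta_j)$ meets $C(\theta_0',\dots,\theta_j')$, then $|u-u'|\ll2^{-l_ja}$ for all $u\in\theta_j$ and $u'\in\theta_j'$.
\end{lemma}

\begin{proof}
Put $\eta=2^{-a}$. Translating all the classes by an integer transforms both sets by the bijection (\ref{shift}). So we may assume that $0\in\theta_0$. The classes $\theta_i,\theta_i'$ then lie in $U_i$ for $0\le i\le j$.

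First we locate $\theta_0'$. If $u,u'$ lie in a class $\theta$ of modulus at least $2^a$, then $|A(u)^{-1}A(u')|\ll\eta$. The same bound holds on the group that these elements generate, so every element of $C_\theta$ is $A(u)+O(\eta)$. The hypothesis therefore gives $g_j(t)=g_j(t')+O(\eta)$ for all $t\in\prod\theta_i$ and $t'\in\prod\theta_i'$. The differential of $g_j$ is injective at $(t_i^*-t_0^*)_{i\le j}$, so for large $c$ this implies $|t-t'|\ll\eta$. In particular $|u|\ll\eta$ on $\theta_0\cup\theta_0'$. Since $\rho(A(u))\ll|u|$, both $C_{\theta_0}$ and $C_{\theta_0'}$ lie in the group
\[ B=\{x:\rho(x)\le C\eta\} \]
if $C$ is a large constant.

Put $B_0=B$ and $B_i=B\,h_i(U^i)$. Let $\theta\in\Pcal_{l_ia}$ lie in $U_i$, and let $u,u'\in\theta$. We apply Lemma \ref{ballbox}(a) with both indices equal to $i$ and with $z=u'-u$, so that $|z|^{1/l_i}\le\eta$. If $C$ is large enough, it shows that $B_{i-1}A_i(u)\subset B_{i-1}A_i(u')$. By symmetry, the set $B_{i-1}A_i(u)$ does not depend on $u\in\theta$. Thus $B_{i-1}$ is invariant under right multiplication by each $A_i(u)A_i(u')^{-1}$, and hence
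\[ B_{i-1}\,C_\theta^{(-1)^i}=B_{i-1}A_i(u)\subset B_i\qquad(u\in\theta). \]

By induction, $C(\theta_0,\dots,\theta_j)\subset B_{j-1}A_j(u)$ for $u\in\theta_j$. In the same way $C(\theta_0',\dots,\theta_j')\subset B_{j-1}A_j(u')$ for $u'\in\theta_j'$. As these sets meet, there are $t,t'\in U^j$ with $t_j=u$, $t_j'=u'$ and $h_j(t')h_j(t)^{-1}\in B$. Lemma \ref{ballbox}(b) now gives $|u-u'|\ll\eta^{l_j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Suppose first that the $\sig_i$ are as in Lemma \ref{overlap}. Put $W_j=\Pi(F^{(0)}_{\sig_0},\dots,F^{(j)}_{\sig_j})$. For $j\ge1$ we have
\[ W_j=\sum_{\theta\in\Pcal_{l_ja},\ \theta\subset\sig_j}W_{j-1}H_\theta, \]
where $H_\theta$ is $F^{(j)}_\theta$ or its adjoint. The term indexed by $\theta$ is supported in the union of the sets $C(\theta_0,\dots,\theta_{j-1},\theta)$. By Lemma \ref{overlap}, each element of $\Ga$ lies in the supports of $O(1)$ terms. Therefore
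\[ \|W_j\|_2^2\ll\sum_\theta\|W_{j-1}H_\theta\|_2^2\le\|W_{j-1}\|_2^2\,w_{l_ja}(F^{(j)})^2. \]
Using this for $j=d-1,\dots,1$ proves the estimate for this tuple, and hence for every tuple of smaller classes.

Now take any transverse tuple. The closure of $\sig_0\times\dots\times\sig_{d-1}$ in $\Z_2^d$ is compact, and $\Delta$ has no zero on it. So it can be partitioned into finitely many products of classes for which the estimate has just been proved. The triangle inequality completes the proof.
\end{proof}

This finishes the proof of Theorems \ref{restriction} and \ref{decoupling}, and of the upper bound in Theorem \ref{main}.

\section{Arbitrary curves and fractional integrals}\label{sec_app}
Let $\Omega_s$ be the set of products of $s$ factors $A(m_i)^{\pm1}$ with $1\le m_i\le N$. For each choice of signs, a coordinate of weight $l$ of such a product is a fixed rational form of degree $l$ in the $m_i$. It therefore takes $O(N^l)$ values, and
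\beq\label{box}
|\Omega_s|\ll N^D.
\eeq
Let $r_s$ be the kernel of $\Pi(S_N,\dots,S_N)$, with $s$ factors. It is supported in $\Omega_s$, and
\beq\label{reps}
\sum_xr_s(x)=N^s,\qquad\sum_xr_s(x)^2=J_s(N).
\eeq

Without any invariance, we can show that sufficiently long products are spread almost evenly over the values that they take.

\begin{cor*}
Let $H$ be a simply connected nilpotent Lie group of step at most $r$. Let $P:\R\to H$ be a polynomial curve with $P(0)=e$ such that $P^{-1}P'$ has degree less than $k$. Let $V$ be the number of distinct alternating products $P(m_1)P(m_2)^{-1}\cdots$ of length $s$ with $1\le m_i\le N$. If $s\ge\frac12(k+1)(k+k^2+\dots+k^r)$, then the number $J$ of solutions of (\ref{system}) for the curve $P$ satisfies
\[ N^{2s}/V\le J\ll N^{2s+\ep}/V. \]
The implied constant depends only on $k,r,s$ and $\ep$.
\end{cor*}

\begin{proof}
Let $A$ be the curve of example (c). By Witt's formula, the brackets of length $i$ span a space of dimension at most $k^i/i$. By symmetry among the generators, their average weight is $i(k+1)/2$. Hence $s\ge D$.

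Send $Y_j$ to the coefficient of $t^{j-1}$ in $P^{-1}P'$. This defines a homomorphism $\pi:G\to H$ with $\pi\circ A=P$. Then $J$ is the sum of the squares of the pushforward $\pi_*r_s$, and the lower bound follows from the Cauchy--Schwarz inequality. Let $Z$ be a largest fiber of $\pi$ in the support of $r_s$. Multiplying $Z$ by one element from each of the $V$ fibers gives $V$ disjoint subsets of $\Omega_{2s}$. So $V|Z|\ll N^D$ by (\ref{box}), and Theorem \ref{main} gives
\[ J\le|Z|\,J_s(N)\ll N^{2s+\ep}/V.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractional}]
We use the Hausdorff--Young inequality $\|f\|_{p'}\le\|f\|_{\ell^p(\Ga)}$ for $1\le p\le2$, where $f$ is viewed on the left as an element of $\Mcal$; see \cite{Kun}. Let $1/p_0=1/2+1/(2D)$. By H\"older's inequality and Theorem \ref{restriction},
\[ \|f*S_N\|_{\ell^2}\le\|f\|_{p_0'}\|S_N\|_{2D}\ll N^{1/2+\ep}\|f\|_{\ell^{p_0}}. \]
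The same holds for $S_N^*$. By duality, convolution with $S_N$ also maps $\ell^2$ to $\ell^{p_0'}$ with norm $O(N^{1/2+\ep})$. Its norm on $\ell^1$ and on $\ell^\infty$ is $N$. By interpolation, for $1/2\le\lam_0<1$ its norm from $\ell^p$ to $\ell^q$ is $O(N^{\lam_0+\ep})$ when
\[ 1/q=1/p-(1-\lam_0)/D,\qquad1/q\le\lam_0,\qquad1/p\ge1-\lam_0. \]
By the inclusions between $\ell^p$ spaces, the equality may be replaced by $\le$.

If $p,q$ satisfy (i) and (ii), then they satisfy these conditions for some $\lam_0\in[1/2,\lam)$. Finally
\[ |T^\lam f|\ll\sum_{j\ge0}2^{-\lam j}\,|f|*S_{2^j}, \]
and the norms of the terms are summable.
\end{proof}

\section{Necessary conditions}\label{sec_nec}
Taking $m_{2i-1}=m_{2i}$ for all $i$ in (\ref{system}) gives $J_s(N)\ge N^s$. By (\ref{box}), (\ref{reps}) and the Cauchy--Schwarz inequality, $J_s(N)\gg N^{2s-D}$. This completes the proof of Theorem \ref{main}.

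Given a finite $q\ge2$, choose $s$ with $2s\ge q$. Since $\|S_N\|_\infty\le N$,
\[ \|S_N\|_q^q\ge N^{q-2s}J_s(N)\gg N^{q-D}. \]
So the exponent $1/2-D/q$ in Theorem \ref{restriction} cannot be lowered, and Theorem \ref{decoupling} fails for every $q>2D$.

Lastly, suppose that $T^\lam$ maps $\ell^p(\Ga)$ to $\ell^q(\Ga)$. Applied to the point mass at $e$, it gives the value $m^{-\lam}$ at each of the distinct points $A(m)$. This forces $1/q<\lam$. The same test for the adjoint forces $1/p>1-\lam$, so (ii) is necessary.

For (i), let $f$ be the characteristic function of $\Omega_{D+1}$. Then $T^\lam f\ge N^{1-\lam}$ on $\Omega_D$. By (\ref{reps}) and Theorem \ref{main}, $|\Omega_D|\ge N^{2D}/J_D(N)\gg N^{D-\ep}$. Together with (\ref{box}), this gives
\[ N^{1-\lam}N^{(D-\ep)/q}\ll N^{D/p}. \]
Letting $N\to\infty$ and then $\ep\to0$, we obtain $1/q\le1/p-(1-\lam)/D$.

\end{document}
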